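\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\bB}{\mathbb B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
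\title[The critical fractional equation in convex domains]{Nontrivial solutions to the critical fractional Lane--Emden--Fowler equation in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Pohozaev's nonexistence theorem fails for the restricted fractional Laplacian at the critical exponent. For every sufficiently large $N$ and every $s\in(0,1)$, we construct smooth uniformly convex domains in $\R^N$, arbitrarily close to a ball, in which $(-\Delta)^su=|u|^{4s/(N-2s)}u$ has a sign-changing solution with zero exterior data. This answers a question left open by Ros-Oton and Serra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $s\in(0,1)$, $N>2s$ and $p=\frac{N+2s}{N-2s}$, and let $\Omega\subset\R^N$ be a smooth bounded domain. We study the critical problem
\begin{equation}\label{main}
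\begin{cases}
(-\Delta)^su=|u|^{p-1}u&\text{in }\Omega,\\
u=0&\text{in }\R^N\setminus\Omega,
\end{cases}
\end{equation}
where $(-\Delta)^s$ is the restricted, or integral, fractional Laplacian.

For $s=1$, solvability depends on the shape of the domain. Bahri and Coron \cite{BC} found a positive solution whenever $\Omega$ has nontrivial $\Z_2$-homology. In a star-shaped domain, Pohozaev's identity \cite{P} and unique continuation from the boundary show that there is no nontrivial solution, whatever its sign.

This nonexistence theorem is a starting point of blow-up analysis. Choi and Kim \cite{CK}, extending the work of Bahri, Li and Rey \cite{BLR} to $s<1$, proved that a sequence of slightly subcritical positive solutions with bounded energy has a subsequence which either converges to a solution of \eqref{main} or splits into bubbles. In star-shaped domains the first alternative is impossible, because \eqref{main} has no positive solution there \cite{FW,RS}. To treat solutions of arbitrary sign in the same way, one has to know whether \eqref{main} has any nontrivial solution in such a domain.

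Ros-Oton and Serra stated this as an open problem in \cite{RS}, after Corollary 1.3. It is raised again in \cite{MSS,DJ}. We prove that solutions can exist, even in convex domains.

\begin{thm}\label{thm}
There is an integer $N_0$ with the following property. For every $N\ge N_0$ and every $s\in(0,1)$, there are smooth uniformly convex domains
\[
\Omega_k=\{r\omega:\ \omega\in S^{N-1},\ 0\le r<\rho_k(\omega)\},\qquad \rho_k\to1\ \text{ in }C^\infty(S^{N-1}),
\]
such that \eqref{main} has a sign-changing solution $u_k\in C^{1,s}(\R^N)$ in $\Omega_k$. Near $\partial\Omega_k$, the solution is positive and comparable to $\dist(\cdot,\partial\Omega_k)^{1+s}$.
\end{thm}

\begin{rem}
The number $N_0$ does not depend on $s$, but we have not computed it. The domain is one of the unknowns of our construction. We make no claim about the ball itself, about low dimensions, or about the spectral fractional Laplacian.
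\end{rem}

The theorem should be compared with the following result, in which $d=\dist(\cdot,\partial\Omega)$ and $\mathbf n$ is the outward normal.

\begin{thmA}[Ros-Oton and Serra \cite{RS}]
Let $\Omega$ be a bounded $C^{1,1}$ domain. Every bounded solution of \eqref{main} satisfies
\[
\int_{\partial\Omega}(u/d^s)^2\,x\cdot\mathbf n\,dS=0 .
\]
If $\Omega$ is star-shaped, then \eqref{main} has no positive bounded solution, and it has no nontrivial bounded solution when $p$ is replaced by a larger exponent.
\end{thmA}

Thus positivity cannot be dropped at the critical exponent. Moreover, the condition $u/d^s=0$ on the whole boundary does not force a solution of \eqref{main} to vanish. Earlier results on the sign-changing problem point in the opposite direction. Djitte and Jarohs \cite{DJ} exclude certain antisymmetric solutions by a Hopf lemma, and Dipierro, Soave and Valdinoci \cite{DSV} study such lemmas for sign-changing solutions of linear equations. To our knowledge, no nontrivial solution of \eqref{main} in a bounded star-shaped domain was known for any $N$ and $s$.

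\medskip
The proof has four steps.

\noindent\textbf{Step 1.} A free boundary problem near the ball;

\noindent\textbf{Step 2.} A doubly periodic array of bubbles which is balanced by itself;

\noindent\textbf{Step 3.} An equilibrium of charged tori with prescribed moments;

\noindent\textbf{Step 4.} A finite-dimensional reduction which joins these objects.

By Theorem A, a solution in a convex domain must satisfy the extra condition $u/d^s=0$. In \textbf{Step 1} we meet this condition by moving the boundary. This is possible when the Riesz potential of the concentrated part of $|u|^{p-1}u$ is close to a certain combination of $|x|^{2s-N}$ and $|x|^{2s-N-2}$. An isotropic second moment produces the second function, since
\[
\Delta|x|^{2s-N}=2(1-s)(N-2s)|x|^{2s-N-2}.
\]
This mechanism disappears at $s=1$.

We therefore need a cluster of bubbles with almost zero total mass and a nonzero isotropic second moment. The balance conditions of the kind found in \cite{BLR,CK} leave no evident parameter for this purpose. In \textbf{Step 2} we find a planar lattice of positive and negative bubbles whose interaction matrix is singular at one aspect ratio. Near that ratio the amplitude of the array is determined by a nonlinear term, which we prove to be nonzero in high dimensions. Wrapping the array around a torus, we obtain a charged torus whose charge can be adjusted through the integers defining the lattice. In \textbf{Step 3} we put finitely many such tori in equilibrium and give them the required moments. \textbf{Step 4} corrects the resulting approximation to an exact solution.

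\begin{rem}
Sign-changing entire solutions with many bubbles on circles or tori were constructed by del Pino, Musso, Pacard and Pistoia \cite{DMPP1,DMPP2}. See also \cite{MMW}, and \cite{GM} for the fractional equation. Those bubbles are balanced against a background solution, which is absent here. Our weighted estimates follow the approach of Wei and Yan \cite{WY} and of Li, Wei and Xu \cite{LWX}. As in Peng, Wang and Yan \cite{PWY}, we obtain the smallest reduced equations from local Pohozaev identities. Smoothness of the free boundary is proved by Angenent's parameter trick \cite{An}.
\end{rem}

Section \ref{s:pre} collects preliminary facts. Sections \ref{s:fb}, \ref{s:lat} and \ref{s:eq} carry out the first three steps. Section \ref{s:red} sets up the reduction, and Section \ref{s:proof} proves the theorem. Appendix \ref{a:V} evaluates the nonlinear term of Step 2, and Appendix \ref{a:reg} contains the regularity estimates for Step 1.

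\medskip
\noindent\textbf{Notations.}

\smallskip\noindent - We put $\alpha=N-2s$, $\beta=\alpha/2$ and $q=p+1=N/\beta$. We always assume $N\ge12$, so that $1<p<2$ and $(\alpha-2)p>N-2$.

\smallskip\noindent - $B_r(x)$ is an open ball and $B_r=B_r(0)$. For noninteger $\sigma>0$, $C^\sigma$ is the H\"older space of order $\sigma$.

\smallskip\noindent - We write $X\asymp Y$ if $X/Y$ lies between two positive constants. All limits as $N\to\infty$ are uniform in $s\in(0,1)$.

\section{Preliminaries}\label{s:pre}

\subsection{Riesz Potentials and Bubbles}
Let $I[g]=|\cdot|^{-\alpha}*g$, and let $\cL$ be the positive multiple of $(-\Delta)^s$ for which $\cL I[g]=g$. Put
\[
U_{\lambda,z}(x)=\Big(\frac{\lambda}{\lambda^2+|x-z|^2}\Big)^\beta,\qquad f(t)=\kappa|t|^{p-1}t,
\]
where $\kappa>0$ is chosen so that $U_{\lambda,z}=I[f(U_{\lambda,z})]$. Then $\int f(U_{\lambda,z})=\lambda^\beta$. After multiplication of $u$ by a constant, the equation in \eqref{main} becomes $\cL u=f(u)$. Since $p<2$, for $t\neq0$ and all $e\in\R$ we have
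\begin{equation}\label{taylor}
|f'(t+e)-f'(t)|\le C|t|^{p-2}|e|,\qquad |f(t+e)-f(t)-f'(t)e|\le C|t|^{p-2}e^2 .
\end{equation}
By \cite{DPS}, every bounded solution of $\cL\phi=f'(U_{\lambda,z})\phi$ in $\R^N$ is a linear combination of the derivatives of $U_{\lambda,z}$ in $\lambda$ and $z$.

\begin{lem}\label{l:pair}
We have $\int f(U_{\lambda,z})U_{\lambda',z'}=\mathcal J(\varsigma)$, where $\varsigma=(\lambda^2+\lambda'^2+|z-z'|^2)/(\lambda\lambda')$. As $\varsigma\to\infty$,
\[
\mathcal J(\varsigma)=\varsigma^{-\beta}(1+O(\varsigma^{-2s})),\qquad \mathcal J'(\varsigma)=-\beta\varsigma^{-\beta-1}(1+O(\varsigma^{-2s})).
\]
\end{lem}
\begin{proof}
By conformal invariance, the integral depends only on the hyperbolic distance between $(z,\lambda)$ and $(z',\lambda')$, whose hyperbolic cosine is $\varsigma/2$. As a function of $(z',\lambda')$, the bubble is an eigenfunction of the hyperbolic Laplacian with eigenvalue $\beta(\beta-N)$. Hence
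$(\varsigma^2-4)\mathcal J''+(N+1)\varsigma\mathcal J'=\beta(\beta-N)\mathcal J$.
Near infinity this equation has a basis of solutions given by $\varsigma^{-\beta}$ and $\varsigma^{-\beta-2s}$ times power series in $\varsigma^{-2}$. Letting $\lambda'\to\infty$ identifies the leading coefficient.
\end{proof}

\subsection{Regularity}
We use the interior Schauder estimate (see \cite{RS2}): if $\cL u=g$ in $B_1$ and $\sigma,\sigma+2s$ are positive nonintegers, then
\[
\|u\|_{C^{\sigma+2s}(B_{1/2})}\le C\Big(\|g\|_{C^\sigma(B_1)}+\|u\|_{L^\infty(B_1)}+\int\frac{|u|}{(1+|x|)^{N+2s}}\Big).
\]
For bounded $g$, the analogous bound holds in every H\"older space of order less than $2s$.

We also use the boundary estimate of \cite{G} and \cite[Theorem 1.4]{AR}. Suppose that $u$ is bounded, vanishes outside $B_1$, and solves $\cL u=g$ in $B_1$. If $g$ is $C^\sigma$ up to the boundary near a point of $\partial B_1$, and $\sigma,\sigma+s,\sigma+2s$ are positive nonintegers, then $u/(1-|x|^2)^s$ is $C^{\sigma+s}$ up to the boundary near that point. Its norm is controlled by $\|u\|_\infty$ and the local norm of $g$.

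\subsection{Dilations and Translations}
For $X(x)=x$, or for a constant vector field $X$, let
$\cK_Xu=X\cdot\nabla u+\frac\beta N(\operatorname{div}X)u$. Then
\begin{equation}\label{conf}
f(u)\cK_Xu=\frac\kappa q\operatorname{div}(|u|^qX),\qquad \int g\,\cK_XI[g]=0,\qquad\int\cK_Xu\;\cL u=0
\end{equation}
for compactly supported $g\in C^1$ and $u\in C^{1,s}$. For smooth functions, the last two identities express the invariance of $\int gI[g]$ and $\int u\cL u$. The general case follows by mollification, since $1+s>2s$.

\section{A Free Boundary Problem near the Ball}\label{s:fb}

Green's function of $\cL$ in $B_1$ with pole at $0$ is $r^{-\alpha}\Theta(r)$, where $r=|x|$ and
\[
\Theta(r)=c\int_0^{(r^{-2}-1)_+}t^{s-1}(1+t)^{-N/2}dt,\qquad\Theta(0+)=1;
\]
see \cite{BGR}. Its regular part $H=r^{-\alpha}(1-\Theta)$ is bounded, and $\cL H=0$ in $B_1$. Put $\Theta_1=\int_0^1t\,\Theta(t)\,dt$ and
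\[
v_0=\Theta_1r^{-\alpha-2}-\tfrac12r^{-\alpha},\qquad h_0(x)=\int_0^1t^{\alpha+1}H(tx)\,dt .
\]
Then $\cL h_0=0$ in $B_1$, and a change of variable gives
\[
w_0:=v_0+h_0=r^{-\alpha-2}\int_r^\infty t\,\Theta(t)\,dt .
\]
Thus $w_0=0$ outside $B_1$. The functions $w_0/(1-r)^{1+s}$ and $-w_0'/(1-r)^s$ are smooth and positive for $0<r\le1$.

Let $\cD$ be the Banach space of bounded continuous functions on $\{|x|\ge\frac18\}$ which have six bounded continuous derivatives on $\{|x|\ge\frac14\}$, with a rotation invariant norm. We call a family of functions $v\in\cD$ \emph{smoothly bounded} if their derivatives of each order are uniformly bounded on $\{|x|\ge\frac14\}$, and the maps $SO(N)\ni\mathsf O\mapsto v\circ\mathsf O\in\cD$ are smooth with uniformly bounded derivatives of each order.

\begin{prop}\label{p:fb}
For $(v,\ep)$ near $(v_0,0)$ in $\cD\times\R$, there are a domain $\Omega=\{r\omega:r<\rho(\omega)\}\supset B_{1/2}$ and a continuous function $h$ on $\R^N$, with $\|h\|_\infty\le C$, such that $w=v+h$ satisfies
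\[
\cL h=\ep\,\one_{\{|x|>1/8\}}f(w)\ \text{ in }\Omega,\qquad w=0\ \text{ in }\R^N\setminus\Omega .
\]
Moreover, $w\in C^{1,s}(\{|x|\ge\frac12\})$ and $w\asymp\dist(\cdot,\partial\Omega)^{1+s}$ in $\Omega\setminus B_{1/8}$.

The map $(v,\ep)\mapsto(h,\rho)$ commutes with $O(N)$, is continuous in the supremum norms of $h$ and $\rho$, and sends $(v_0,0)$ to $(h_0,1)$. If $v$ ranges over a smoothly bounded family, then $\rho$ ranges over a bounded subset of $C^\infty(S^{N-1})$.
\end{prop}

Fix $0<\gamma<\min\{s,1-s\}$ and put $\sigma=1+\gamma-s\in(0,1)$. Let
\[
\mathcal Y=L^\infty(B_1)\cap C^\sigma(\{\tfrac14\le|x|\le1\}).
\]
Let $\mathcal X$ be the space of weak solutions $\phi$ of the Dirichlet problem in $B_1$ with $\cL\phi\in\mathcal Y$, normed by $\|\cL\phi\|_{\mathcal Y}$. With $d(x)=1-|x|$, let $\mathcal Z$ be the space of vector fields on $\overline{B_1}$ with finite norm
\[
\|\xi\|_{\mathcal Z}=\|\xi\|_{C^{1+\gamma}(\overline{B_1})}+\sup_{x\in B_1}d(x)^s[D\xi]_{C^{\gamma+s}(B_{d(x)/2}(x))}.
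\]
Choose a smooth radial cutoff $\zeta$ which is $0$ in $B_{1/2}$ and $1$ outside $B_{3/4}$. The next two lemmas are proved in Appendix \ref{a:reg}.

\begin{lem}\label{l:xi}
The map $\phi\mapsto\xi_\phi=-\zeta\phi\,\nabla w_0/|\nabla w_0|^2$ is bounded from $\mathcal X$ to $\mathcal Z$.
\end{lem}

\begin{lem}\label{l:hol}
Let $\Phi=\mathrm{id}+\xi$ with $\xi$ small in $\mathcal Z$, and let $a=\zeta w_0+b$ with $b\in C^{1+\gamma+s}$ supported in $\overline{B_{3/4}}$. Extend $a\circ\Phi^{-1}$ by zero outside $\Phi(B_1)$. Then $(\xi,b)\mapsto[\cL(a\circ\Phi^{-1})]\circ\Phi$ is real analytic with values in $C^\sigma(\overline{B_1})$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:fb}]
Put $\tilde v(x)=\zeta(2x)v(x)$. For small $\phi\in\mathcal X$, define
\begin{gather*}
\Phi=\mathrm{id}+\xi_\phi,\qquad\Omega=\Phi(B_1),\\
a=\zeta w_0+(1-\zeta)(h_0+\phi+\tilde v),\qquad h=a\circ\Phi^{-1}-\tilde v .
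\end{gather*}
The map $\Phi$ is the identity in $B_{1/2}$ and preserves rays. Hence $\Omega$ is a radial graph, with $\rho(\omega)=1+\omega\cdot\xi_\phi(\omega)$. The function $w=v+h$ vanishes outside $\Omega$, and
\[
w\circ\Phi=w_0+(1-\zeta)(\phi+v-v_0)\quad\text{for }\tfrac18\le|x|<1 .
\]
This formula and Lemma \ref{l:xi} give the stated regularity and size of $w$. It remains to solve
\[
\mathcal N(\phi,v,\ep):=(\cL h)\circ\Phi-\ep\,\one_{\{|x|>1/8\}}f(w\circ\Phi)=0\quad\text{in }\mathcal Y .
\]

We claim that $\mathcal N$ is $C^1$. Its second term is analytic, because $w\circ\Phi$ depends on the unknowns only where $w_0$ is bounded away from zero. For the first term, use a cutoff to write $a=a_1+a_2$, where $a_1$ is supported in $B_{7/16}$ and $a_2=0$ in $B_{3/8}$. Lemma \ref{l:hol} applies to $a_2$ by interior regularity. The remaining part is $[\cL(a_1-\tilde v)]\circ\Phi$. The function $\cL(a_1-\tilde v)$ is a continuous affine function of $(\phi,v)$, with values in $\mathcal Y$ and in $C^4(\{|x|\ge\frac{15}{32}\})$. Since $\Phi$ moves no point of $B_{1/2}$, the claim follows.

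We have $\mathcal N(0,v_0,0)=0$. At this point, the derivative of $h$ in the direction $\phi$ is
$-\xi_\phi\cdot\nabla w_0+(1-\zeta)\phi=\phi$.
Differentiating $\mathcal N\circ\Phi^{-1}=\cL h$ in the sense of distributions, we get $D_\phi\mathcal N(0,v_0,0)=\cL$. This is an isomorphism from $\mathcal X$ to $\mathcal Y$, so the implicit function theorem applies. Local uniqueness gives the equivariance.

Finally, if $v$ belongs to a smoothly bounded family, then $(\phi,\mathsf O)\mapsto\mathcal N(\phi,v\circ\mathsf O,\ep)$ is smooth, with uniform bounds of every order. The implicit function is therefore smooth in $\mathsf O$, with uniform bounds. The last assertion follows from $\rho[v,\ep](\mathsf O\omega)=\rho[v\circ\mathsf O,\ep](\omega)$.
\end{proof}

\section{A Balanced Periodic Array}\label{s:lat}

For $L\in[1.1,1.4]$, let $\Lambda=2\Z\times2L\Z\subset\R^2\subset\R^N$, and consider its three cosets
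\[
\Lambda_0=(0,L)+\Lambda,\qquad\Lambda_1=\Lambda,\qquad\Lambda_2=(1,0)+\Lambda .
\]
Define a symmetric $3\times3$ matrix by
\[
M_{jj'}(L)=\sum_{z'\in\Lambda_{j'}\setminus\{z\}}|z-z'|^{-\alpha},\qquad z\in\Lambda_j .
\]
Suppose that $M(L_*)a^*=0$. For $L=L_*$, $z\in\Lambda_j$ and $z'\in\Lambda_{j'}\setminus\{z\}$, put
\[
Q_z=\frac{a_j^*}{|x-z|^{\alpha}},\qquad e_{zz'}=\frac{a^*_ja^*_{j'}}{|z-z'|^{\alpha}},\qquad
\tau_{jj'}=\sum_{z'\in\Lambda_{j'}\setminus\{z\}}\frac{e_{zz'}}{|z-z'|^2}.
\]
Let $Q=\sum_zQ_z$, the sum being over all three cosets. For $z\in\Lambda_j$, set
\begin{equation}\label{Vj}
\cV_j=\int_{\R^N}\Big[f(Q)-\sum_{z'}f(Q_{z'})-f'(Q_z)(Q-Q_z)\Big]Q_z\,dx,\qquad\cV=\cV_0+\cV_1+\cV_2 .
\end{equation}
These integrals converge absolutely. Indeed, by \eqref{taylor} the local singularities have order at most $\alpha<N$, and $Q=O(\dist(x,\R^2)^{2-\alpha})$ far from the plane.

\begin{prop}\label{p:lat}
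For all large $N$, there are $L_*\in(1.1,1.4)$ and $a^*\in\ker M(L_*)$ such that:
\begin{enumerate}
\item the numbers $a^*_0,a^*_1,a^*_2$ and their sum are nonzero;
\item $(M_{jj'}(L_*))_{j,j'=1,2}$ is invertible, and $\mu:=a^*\cdot M'(L_*)a^*>0$;
\item with $y_0=0$, the map $(y_1,y_2)\mapsto\big(\sum_{j'}\tau_{jj'}(y_j-y_{j'})\big)_{j=1,2}$ is invertible;
\item $\cV<0$.
\end{enumerate}
\end{prop}
\begin{proof}
The three diagonal entries of $M$ are equal. As $N\to\infty$, nearest neighbours dominate each sum. Thus
\[
M_{00}\sim2\cdot4^{-\beta},\qquad M_{12}\sim2,\qquad M_{01}\sim2L^{-2\beta},\qquad M_{02}\sim4(1+L^2)^{-\beta},
\]
with relative errors which are exponentially small in $C^1([1.1,1.4])$. The block in (2) is therefore invertible. Its Schur complement is
\[
M_{00}-\frac{2M_{01}M_{02}M_{12}-M_{00}(M_{01}^2+M_{02}^2)}{M_{12}^2-M_{00}^2}
=M_{00}\Big[1-(4+o(1))\Big(\frac4{L^2(1+L^2)}\Big)^\beta\Big],
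\]
again in the $C^1$ sense. It has a zero $L_*$ with positive derivative, which gives (2). Moreover,
\[
\Big(\frac4{L_*^2(1+L_*^2)}\Big)^\beta\to\frac14,\qquad L_*^2\to L_\infty^2:=\frac{\sqrt{17}-1}2 .
\]
Normalize $a^*_0=2^\beta$. The last two rows of $Ma^*=0$ give
\[
a_1^*\sim-2^{\beta+1}(1+L_*^2)^{-\beta},\qquad a^*_2\sim-2^\beta L_*^{-2\beta},
\]
which proves (1). For nearest neighbour pairs of the indicated types we obtain the following table.
\begin{equation}\label{table}
\begin{array}{c|cccc}
(j,j')&(0,0)&(1,2)&(0,1)&(0,2)\\ \hline
\text{number of pairs modulo }\Lambda&1&2&2&4\\
\lim e_{zz'}&1&\frac12&-\frac12&-\frac14
\end{array}
\end{equation}
Since $|a_j^*|^{1/\beta}$ tends to $2$, $2/(1+L_\infty^2)$ and $2/L_\infty^2$ for $j=0,1,2$, every other pair satisfies
\begin{equation}\label{long}
|e_{zz'}|\le\min\{c_0,\,C/|z-z'|\}^\alpha
\end{equation}
with absolute constants $c_0<1$ and $C$.

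It follows that $\tau_{12}\to1$, $\tau_{01}\to-1/L_\infty^2$ and $\tau_{02}\to-1/(1+L_\infty^2)$. The determinant in (3) is
\[
\tau_{01}\tau_{02}+\tau_{12}(\tau_{01}+\tau_{02})\to-\frac2{1+L_\infty^2}\ne0 .
\]
Assertion (4) is proved in Appendix \ref{a:V}.
\end{proof}

\section{An Equilibrium of Charged Tori}\label{s:eq}

Write $\R^N=\mathbb C^4\times\R^n$ with $n=N-8$, and let $\be_1,\dots,\be_n$ be the standard basis of $\R^n$. Index the complex coordinates by $\mathbb F_2^2$, and label the nonzero elements of this group by $\iota=1,2,3$. Each $\iota$ divides the coordinates into two pairs $\{i,i+\iota\}$. Let $\Sigma_\iota\subset S^7$ be the union of the two corresponding tori $\{|x_i|=|x_{i+\iota}|=1/\sqrt2\}$.

A \emph{shell} $T$ of type $\iota$ at the position $P_T=(r,y)\in(0,\infty)\times\R^n$ is the set $r\Sigma_\iota\times\{y\}$. If it has \emph{charge} $c_T$, it carries the uniform measure $\nu_T$ of total mass $c_Tr^\beta$. For $\bt=(t_+,t_-,t_0,Y)$ with $t_-<0<t_+$ and $Y>1$, we use the following shells, where $1\le i\le n$.
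\[
\begin{array}{c|ccc}
\text{shell}&\text{type}&\text{position}&\text{charge}\\ \hline
\mathsf A_\pm&1&(e^{t_\pm},0)&\fa/2\\
\mathsf B&2&(1,0)&-1\\
\mathsf C_{\pm i}&3&e^{t_0}\big(Y^{-1},\pm\sqrt{1-Y^{-2}}\,\be_i\big)&\fc/(2n)
\end{array}
\]
Put $\mathsf C=\mathsf C_{+1}$ and $\nu=\sum_T\nu_T$. Define the forces
\[
F_T(X)=\int\cK_XI[\nu-\nu_T]\,d\nu_T,\qquad
\mathbf F(\bt)=\big(F_{\mathsf A_+}(x),F_{\mathsf A_-}(x),F_{\mathsf C}(x),F_{\mathsf C}(\be_1)\big).
\]
All derivatives in $\bt$ are taken with the charges fixed.

\begin{prop}\label{p:eq}
Let $N$ be large. For every $\eta\in[0,1]$, there are $\fa,\fc,m_2>0$ and $\bt^*$ such that $\mathbf F(\bt^*)=0$, the matrix $D\mathbf F(\bt^*)$ is invertible, and
\begin{equation}\label{mom}
\int d\nu=-\eta m_2,\qquad\int x\,d\nu=0,\qquad\int x\otimes x\,d\nu=\frac{m_2}N\,\mathrm{Id}.
\end{equation}
For fixed $N$ and $s$, the data $\fa,\fc,m_2,\bt^*$ stay in compact subsets of their ranges, and $D\mathbf F(\bt^*)^{-1}$ stays bounded, as $\eta$ varies.
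\end{prop}
\begin{proof}
Let $\mathcal E=\sum_{\{T,T'\}}\int I[\nu_T]\,d\nu_{T'}$, summed over pairs of distinct shells. The force $F_T(X)$ is the derivative of $\mathcal E$ when $T$ is moved along $X$. Hence $\mathbf F$ is $\nabla_\bt\mathcal E$ multiplied by a smooth invertible matrix, and it suffices to find a nondegenerate critical point of $\mathcal E$.

Let $\omega,\omega'$ be independent uniform points of $\Sigma_\iota,\Sigma_{\iota'}$. Denote the mean of $(x-\omega\cdot\omega')^{-\beta}$ by $g_0(x)$ if $\iota=\iota'$, and by $g_1(x)$ otherwise. The law of $\omega\cdot\omega'$ is independent of $N$. The maximum of its support is $\varpi_0=1$ in the first case and $\varpi_1=\frac12$ in the second. Therefore, locally uniformly for $x>\varpi_l$,
\begin{equation}\label{lap}
g_l(x)^{1/\beta},\quad-\frac{g_l'(x)}{\beta g_l(x)},\quad-\frac{g_l''(x)}{\beta g_l'(x)}\quad\longrightarrow\quad\frac1{x-\varpi_l}\qquad(N\to\infty).
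\end{equation}
Computing the distances, we find $2^\beta\mathcal E=E_{AA}-E_{AB}+E_{CC}-E_{BC}+E_{AC}$, where
\begin{gather*}
E_{AA}=\frac{\fa^2}4g_0(\cosh(t_+-t_-)),\qquad E_{AB}=\frac\fa2\sum_\pm g_1(\cosh t_\pm),\qquad E_{BC}=\fc\, g_1(Y\cosh t_0),\\
E_{CC}=\frac{\fc^2}2\Big[\frac{n-1}ng_0(Y^2)+\frac1{2n}g_0(2Y^2-1)\Big],\qquad E_{AC}=\frac{\fa\fc}2\sum_\pm g_1(Y\cosh(t_\pm-t_0)).
\end{gather*}
Write $t_\pm=\bar t\pm t$, and consider points with $\bar t=t_0=0$ and $(t,Y)\in[\frac1{10},1]\times[\frac32,3]$. There $\partial_{\bar t}\mathcal E=\partial_{t_0}\mathcal E=0$ by evenness.

By symmetry, the first moment of $\nu$ vanishes, and its second moment is block diagonal and scalar on each of $\mathbb C^4$ and $\R^n$. Thus \eqref{mom} is equivalent to
\begin{gather*}
(1+\eta)m_2=\fa\big(\cosh((\beta+2)t)-\cosh(\beta t)\big),\qquad \fc Y^{-\beta}(1-Y^{-2})=\frac nNm_2,\\
\fa\cosh(\beta t)+\fc Y^{-\beta}+\eta m_2=1 .
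\end{gather*}
These equations determine $\fa,\fc,m_2$ as continuous positive functions of $(t,Y,\eta)$, with $\fa\asymp e^{-\beta t}$, $\fc\asymp Y^\beta$ and $m_2\asymp1$. With these charges, the $\beta$-th roots of $E_{AA},E_{AB},E_{CC},E_{BC},E_{AC}$ converge uniformly to
\[
\frac{e^{-2t}}{2\sinh^2t},\qquad\frac{e^{-t}}{\cosh t-\frac12},\qquad\frac{Y^2}{Y^2-1},\qquad\frac Y{Y-\frac12},\qquad\frac{e^{-t}}{\cosh t-\frac1{2Y}},
\]
respectively. The fifth limit is smaller than the second and the fourth. By \eqref{lap}, $E_{AC}$ and its first two derivatives are exponentially small relative to both $E_{AB}$ and $E_{BC}$.

The first limit exceeds the second at $t=\frac1{10}$, and is smaller at $t=1$. The third exceeds the fourth exactly when $Y<2$. Thus $\partial_t\mathcal E$ and $\partial_Y\mathcal E$ have opposite signs on the respective opposite sides of the rectangle. The Poincar\'e--Miranda theorem gives a common zero, which defines $\bt^*$.

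Apart from the contribution of $E_{AC}$, the Hessian at $\bt^*$ is diagonal in $(t,Y,\bar t,t_0)$. By \eqref{lap}, its last two entries have absolute values $\asymp\beta^2E_{AB}$ and $\asymp\beta E_{BC}$, up to the common factor $2^{-\beta}$. At the critical point, $\partial_tE_{AA}\sim\partial_tE_{AB}$ and $\partial_YE_{CC}\sim\partial_YE_{BC}$. So the first two entries are, up to the same factor,
\[
\beta|\partial_tE_{AB}|\Big(2\coth t-\frac{\sinh t}{\cosh t-\frac12}+o(1)\Big),\qquad
\beta|\partial_YE_{BC}|\Big(\frac{2Y}{Y^2-1}-\frac1{Y-\frac12}+o(1)\Big).
\]
Both brackets are bounded below by a positive constant, because $2x^2-x>x^2-1$. The contribution of $E_{AC}$ is negligible relative to all four entries, so the Hessian is invertible. All these estimates are uniform in $\eta$.
\end{proof}

\section{Finite-Dimensional Reduction}\label{s:red}

From now on, $s$ is fixed and $N$ is so large that Propositions \ref{p:lat} and \ref{p:eq} hold. We first fix a large number $R$ and then let $\delta\to0$. Unless stated otherwise, constants may depend on $R$, and $o(1)$ refers to $\delta\to0$. All estimates are uniform in the remaining parameters.

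\subsection{The Approximate Solution}
Apply Proposition \ref{p:eq} with the first of the two numbers
\[
\eta=\frac{\alpha(1-s)}{2N\Theta_1R^2},\qquad\Upsilon_0=\frac{\alpha(1-s)m_2}{N\Theta_1}.
\]
Denote the resulting charges by $c_T^*$. Taylor expansion of the Riesz kernel and \eqref{mom} give
\begin{equation}\label{multi}
\Upsilon_0^{-1}R^{\alpha+2}I[\nu](Rx)=v_0(x)+O(R^{-1}|x|^{-\alpha})\qquad\text{for }|x|\ge\tfrac1{32},
\end{equation}
with the corresponding bounds for all derivatives, and with constants independent of $R$. This remains true if $\bt$ and the charges are changed by $O(R^{-3})$, provided that all $\mathsf C_{\pm i}$ keep a common charge.

Define $\theta^*_T\ne0$ by
\[
c_T^*=\big(\pi/\sqrt{L_*}\big)^\beta\,\theta_T^*\,(a_0^*+a_1^*+a_2^*).
\]
It depends only on the type of $T$. Regard the four characters $\chi$ of $\mathbb F_2^2$ as vectors in $\{\pm1\}^4$. Choose distinct primes $k_\chi$ such that, for a shell $T$ of each type $\iota$,
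\begin{equation}\label{Liota}
L_\iota:=\prod_\chi k_\chi^{\chi(\iota)}=L_*-\delta^{2s}|\theta_T^*|^{p-1}\cV/\mu+O(\delta^{3s}).
\end{equation}
This is possible by the prime number theorem, since the $\log L_\iota$ are independent linear forms in the $\log k_\chi$ and do not change when all $k_\chi$ are multiplied by a common factor. Then choose $k\in4\mathbb N$ so large that
\[
K:=k\prod_\chi k_\chi^{1/2}\ge\delta^{-5}.
\]

Let $\cG\subset O(N)$ be the finite group generated by the following maps:
\begin{itemize}
\item the rotations of $\mathbb C^4$ by the angle vectors $2\pi\chi/(kk_\chi)$;
\item the permutations $i\mapsto i+\iota$ of the complex coordinates, and complex conjugation;
\item the signed permutations of the coordinates of $\R^n$.
\end{itemize}
Parametrize each torus of $\Sigma_\iota$ by $(x^1,x^2)\in\R^2$ through the two angles
$\pi(x^1\pm x^2)/(K\sqrt{L_\iota})$.
Since the $k_\chi$ are coprime, the rotations act on this torus exactly as the lattice $\Lambda$ of Section \ref{s:lat}, with $L=L_\iota$. Conjugation acts by $x\mapsto-x$, and the exchange of the two coordinates acts by $x^2\mapsto-x^2$. Thus each coset $\Lambda_j$ gives one $\cG$-orbit $\Sigma_{\iota j}\subset\Sigma_\iota$, consisting of $K^2$ points.

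The parameters of the construction are $\bt$ and, for $T\in\{\mathsf A_+,\mathsf A_-,\mathsf B,\mathsf C\}$, amplitudes and displacements
\[
a^T=\theta_Ta^*+(0,b_1^T,b_2^T),\qquad y_0^T=0,\quad y_1^T,\quad y_2^T .
\]
Here $y_j^T\in\R\times\{0\}$ if $T\neq\mathsf C$, and $y_j^{\mathsf C}\in\R\times\R\be_1$. The data for the other shells are determined by symmetry. We denote the full list of parameters by $\mathbf p$. It ranges over the compact convex set $\mathcal P$ given by
\[
|\bt-\bt^*|\le R^{-3},\qquad|\theta_T-\theta_T^*|\le R^{-4},\qquad|b_j^T|,\ |y_j^T|\le\delta^{3s/2},
\]
whose centre we call $\mathbf p^*$.

Let $T$ have type $\iota$, and let $r_T$ be the first component of $P_T$. Its \emph{centres of class $j$} are the points $z=(r\omega,y)$ with $\omega\in\Sigma_{\iota j}$ and $(r,y)=KP_T+y_j^T$. For such a point, put
\[
\ell_T=\frac{\pi r_T}{\sqrt{L_\iota}},\qquad\lambda_z=\delta\,\ell_T|a_j^T|^{1/\beta},\qquad W_z=\operatorname{sgn}(a_j^T)\,U_{\lambda_z,z}.
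\]
Let $W=\sum_zW_z$, summed over all centres. Near a centre, the configuration approximates the array of Section \ref{s:lat} dilated by $\ell_T$. Also,
\begin{equation}\label{mass}
\sum_{z\text{ in }T}\int f(W_z)=\delta^\beta K^2c_Tr_T^\beta,\qquad c_T:=\Big(\frac\pi{\sqrt{L_\iota}}\Big)^\beta\sum_ja_j^T=c_T^*+O(R^{-4})+o(1),
\end{equation}
where the constant in $O(R^{-4})$ is independent of $R$. From now on, $\nu$ denotes the measure with positions $\bt$ and these charges $c_T$.

The stabilizer of a centre $z$ in $\cG$ contains a map which reverses both angles about $z$, and a map which exchanges the two coordinate planes of its torus. As $4$ divides $k$, it also contains the map which changes the signs of the other two complex coordinates only. Its fixed space is therefore
\begin{equation}\label{fix}
\R z\ \text{ for }T=\mathsf A_\pm,\mathsf B,\qquad\R z+\R\be_1\ \text{ for }T=\mathsf C .
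\end{equation}
We identify this space with the space of the displacements $y_j^T$.

\subsection{Linear Theory}
Fix $r_0>0$, independent of $\delta$, such that the balls $B_{2r_0}(z)$ are disjoint. Let $\varrho$ be the distance to the set of centres, and define
\begin{gather*}
S=\frac{\delta^\beta(1+\varrho)^2}{(\delta+\varrho)^\alpha},\qquad S_0=\delta^\beta(1+\varrho)^{2-\alpha},\qquad\vartheta=\Big(\frac{\delta(1+\varrho)}{\delta+\varrho}\Big)^{2s},\\
\Psi=\vartheta S_0,\qquad\Psi_*=S^{p-1}S_0,\qquad\|\phi\|=\sup|\phi|/\Psi,\qquad\|g\|_*=\sup|g|/\Psi_* .
\end{gather*}
A ball of radius $r\ge1$ contains at most $Cr^2$ centres. Hence $\sum|W_z|\le CS$ everywhere, and $\sum_{z'\ne z}|W_{z'}|\le C\delta^\beta$ in $B_{r_0}(z)$.

\begin{lem}\label{l:wt}
For $l=0,1$, $x\in\R^N$ and $r\ge1$,
\[
\int_{B_r(x)}\vartheta^l\Psi_*\le C\delta^{\beta+2s(l+1)}r^2,\qquad I[\vartheta^l\Psi_*]\le C\vartheta^l\Psi .
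\]
\end{lem}
\begin{proof}
The centres lie within distance $1$ of a bounded number of tori with radii comparable to $K$. Thus $|\{\varrho\le t\}\cap B_r(x)|\le Cr^2t^{N-2}$ for $1\le t\le r$. The first bound follows because $(\alpha-2)p>N-2$ and $6s<N$.

By dyadic summation, the region $|x-y|\ge(1+\varrho(x))/2$ contributes at most $C\delta^{2s(l+1)}S_0(x)$ to the potential. This suffices, since $\delta^{2s}\le\vartheta$. If $\varrho(x)\ge3$, the remaining ball contributes at most $C\delta^{\beta+2s(l+1)}\varrho(x)^{2s-(\alpha-2)p}$, which obeys the same bound. If $\varrho(x)\le3$, only boundedly many centres are involved, and we use
$I[(\delta+|\cdot|)^{-t}]\le C(\delta+|\cdot|)^{2s-t}$ with $t=4s+2sl\in(2s,N)$.
\end{proof}

Put $Z_{z0}=\lambda_z\partial_{\lambda}W_z$ and $Z_{zi}=\lambda_z\partial_{z_i}W_z$ for $1\le i\le N$. Then
\[
|Z_{z0}|\le C|W_z|,\qquad|Z_{zi}|\le\frac{C\delta|W_z|}{\delta+|x-z|}\quad(i\ge1).
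\]
Multiply $Z_{zi}$ by a fixed nonnegative radial bump function of $(x-z)/\lambda_z$ and by a constant, to obtain functions $Y_{zi}$ with $\int Y_{zi}Z_{zi'}$ equal to $1$ if $i=i'$ and $0$ otherwise. They satisfy $\|Y_{zi}\|_*\le C\delta^{-\alpha}$. Let
\[
V=\sum_zf'(W_z)\one_{B_{r_0}(z)},\qquad\delta_0=1,\qquad\delta_i=\delta\ \ (i\ge1).
\]

\begin{lem}\label{l:lin}
For small $\delta$ and $\|g\|_*<\infty$, there are a unique continuous $\phi$ with $\|\phi\|<\infty$ and a unique $\fm=\sum c_{zi}Y_{zi}$ such that
\[
\phi=I[V\phi+g+\fm],\qquad\int Y_{zi}\phi=0\quad\text{for all }z,i .
\]
They satisfy $\|\phi\|+\|\fm\|_*\le C\|g\|_*$ and
\begin{equation}\label{czi}
c_{zi}=-\int gZ_{zi}+O(\delta_i\delta^{\alpha+4s})\|g\|_* .
\end{equation}
\end{lem}
\begin{proof}
Test the equation with $f'(W_z)Z_{zi}$, whose Riesz potential is $Z_{zi}$. This gives
\[
c_{zi}+\sum_{z'\ne z,\,i'}c_{z'i'}\int Y_{z'i'}Z_{zi}=-\int gZ_{zi}+\int(f'(W_z)-V)\phi Z_{zi}.
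\]
The sum on the left is $O(\delta^\alpha)\max|c_{z'i'}|$. The last integrand vanishes in $B_{r_0}(z)$, and elsewhere it is bounded by $C\|\phi\|\delta_i\vartheta\Psi_*|W_z|$. By Lemma \ref{l:wt}, its integral is $O(\delta_i\delta^{\alpha+4s})\|\phi\|$. Likewise $\int\Psi_*|W_z|\le C\delta^\alpha$. Hence
\[
\|\fm\|_*\le C\delta^{-\alpha}\max|c_{zi}|\le C(\|g\|_*+\delta^{4s}\|\phi\|),
\]
and all the estimates follow once we show $\|\phi\|\le C\|g\|_*$.

Suppose instead that $\|\phi\|=1$ and $\|g\|_*\to0$ along a sequence $\delta\to0$. Since $V\Psi\le C\vartheta\Psi_*$, Lemma \ref{l:wt} gives $|\phi|\le(C\vartheta+o(1))\Psi$. Thus $|\phi|\ge\delta^\beta/C$ at a point within distance $C\delta$ of some centre $z$. In the equation near $z$, the terms $g$, $\fm$ and the other balls $B_{r_0}(z')$ contribute $o(\delta^\beta)$. The functions $\delta^{-\beta}\phi(z+\lambda_z\,\cdot)$ are bounded by $C(1+|\cdot|)^{-2s}$ on $B_{r_0/\lambda_z}$. A subsequence therefore converges locally uniformly to a nonzero bounded solution of $\tilde\phi=I[f'(U_{1,0})\tilde\phi]$. The orthogonality conditions pass to the limit and contradict \cite{DPS}.

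For fixed $\delta$, the map $\phi\mapsto I[V\phi]$ is compact. Existence follows from the Fredholm alternative.
\end{proof}

\subsection{Coupling with the Free Boundary}
Put
\[
\bB=B_{KR/8},\qquad\Upsilon=\Upsilon_0R^{-\alpha-2}\delta^\beta K^{2-\alpha},\qquad\ep=(KR)^{2s}\Upsilon^{p-1}=o(1).
\]
Consider $\cG$-invariant functions $\phi,h\in C(\overline\bB)$ with
\begin{equation}\label{set}
|\phi|\le C_1\Psi,\qquad|h|\le C_2\Upsilon,
\end{equation}
where $C_2$ is the bound in Proposition \ref{p:fb} and $C_1$ is chosen below. Set
\[
u=W+\phi+h\ \text{ in }\bB,\qquad g=\one_\bB f(u)-\sum_zf(W_z)-V\phi .
\]
We claim that $\|g\|_*\le C$ for small $\delta$, with $C$ independent of $C_1$. Note first that $|h|\le CS_0$ in $\bB$. Outside the balls $B_{r_0}(z)$ we have $\vartheta\le C\delta^{2s}$, so $|g|\le CS_0^p\le C\Psi_*$. In $B_{r_0}(z)$, \eqref{taylor} gives
\[
|g|\le C\big(S^{p-1}S_0+S^{p-2}\phi^2\big)\le C(1+C_1^2\delta^{4s})\Psi_* .
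\]
This proves the claim. Let $(\phi',\fm)$ be given by Lemma \ref{l:lin} for this $g$, and fix $C_1$ so that $|\phi'|\le C_1\Psi$.

Next, define
\[
\fg=\one_\bB f(u)+\fm,\qquad\hat\fg(x)=\delta^{-\beta}K^{N-2}\fg(Kx),\qquad v(x)=\Upsilon^{-1}I[\fg](KRx).
\]
We have $|\fg-\sum f(W_z)|\le C\Psi_*$, and $\int_\bB\Psi_*\le C\delta^{\beta+2s}K^2$. Together with \eqref{mass}, this shows that
\begin{equation}\label{weak}
\hat\fg-\nu\rightharpoonup0\ \text{ as measures},\qquad\hat\fg\to0\ \text{ uniformly away from the shells}.
\end{equation}
Also, $\limsup_{\delta\to0}\|\hat\fg\|_{L^1}$ is bounded independently of $R$. By \eqref{multi},
\begin{equation}\label{vclose}
\|v-v_0\|_\cD+\sup_{|x|\ge1/32}|v-v_0|\le C/R+o(1)
\end{equation}
with $C$ independent of $R$. For large $R$ we may therefore apply Proposition \ref{p:fb} to $(v,\ep)$. Let $\Omega$ be the resulting domain, and put $h'(x)=\Upsilon\,h[v,\ep](x/(KR))$.

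The pair $(\phi',h')$ is $\cG$-invariant and again satisfies \eqref{set}. We call $(\mathbf p,\phi,h)$ \emph{consistent} if $(\phi',h')=(\phi,h)$ in $\bB$. In that case $u=I[\fg]+h'$ in $\bB$. Extending $u$ by this formula, we obtain
\begin{equation}\label{approx}
\cL u=f(u)+\fm\ \text{ in }KR\,\Omega,\qquad u=0\ \text{ outside }KR\,\Omega .
\end{equation}
By Proposition \ref{p:fb} and interior regularity, $u\in C^{1,s}(\R^N)$. It remains to find a consistent triple with $\fm=0$.

\section{Proof of the Main Theorem}\label{s:proof}

\subsection{Equations within a Shell}
Let $z$ be a centre of class $j$ in $T$. By symmetry, the vector $\mathbf c_z=(c_{z1},\dots,c_{zN})$ belongs to the space \eqref{fix}. The quantities
\[
\mathcal A_j^T=-\frac{c_{z0}}{\beta\delta^\alpha},\qquad\mathcal B_j^T=\frac{\ell_T^2\,\mathbf c_z}{\alpha\lambda_z\delta^\alpha}
\]
depend only on $T$ and $j$.

\begin{lem}\label{l:red1}
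If $T$ has type $\iota$, then
\begin{align*}
\mathcal A_j^T&=a_j^T\,(M(L_\iota)a^T)_j+\delta^{2s}|\theta_T|^q\cV_j+o(\delta^{2s}),\\
\mathcal B_j^T&=\theta_T^2\sum_{j'}\tau_{jj'}(y_j^T-y_{j'}^T)+O(\delta^{2s}).
\end{align*}
\end{lem}
\begin{proof}
Put $E=f(W)-\sum_{z'}f(W_{z'})$. As above, $|E|\le C\Psi_*$.

\textsc{Step 1.} We show that
\begin{equation}\label{gE}
\int(g-E)Z_{zi}=O(\delta_i\delta^{\alpha+4s}).
\end{equation}
In $B_{r_0}(z)$, \eqref{taylor} gives $|g-E|\le C(S^{p-2}\delta^\beta\Psi+S^{p-1}\Upsilon)$. Multiplied by $|Z_{zi}|$, the first term is at most $C\delta_i\delta^{\alpha+4s}|x-z|^{-6s-1}$, which is integrable. In the rest of $\bB$ we have $|g-E|\le C(\vartheta\Psi_*+S^{p-1}\Upsilon)$, and Lemma \ref{l:wt} handles the first term. The terms containing $\Upsilon$, and the region outside $\bB$, contribute $O(\delta^\alpha K^{2+2s-\alpha})$. Since $K\ge\delta^{-5}$, this proves \eqref{gE}.

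\textsc{Step 2.} Write $E=f'(W_z)(W-W_z)+E_z$. The integral of the first part against $Z_{zi}$ is obtained by applying $\lambda_z\partial_{\lambda_z}$ or $\lambda_z\partial_{z_i}$ to $\sum_{z'\neq z}\int f(W_z)W_{z'}$. By Lemma \ref{l:pair}, each term may be replaced by $\pm(\lambda_z\lambda_{z'})^\beta|z-z'|^{-\alpha}$, with relative error $O(\delta^2+\delta^{4s})$ also after differentiation. Discarding the other tori, and flattening the torus of $z$, changes the normalized sums by $O(1/K)$. The displacements are normal to the torus, so they change the distances by $O(\delta^{3s})$. We obtain
\[
\beta\delta^\alpha\big[a_j^T(M(L_\iota)a^T)_j+o(\delta^{2s})\big]
\]
for $i=0$. For the vector formed by $i=1,\dots,N$, we obtain
\[
-\alpha\lambda_z\delta^\alpha\ell_T^{-2}\Big[\theta_T^2\sum_{j'}\tau_{jj'}(y_j^T-y^T_{j'})+o(\delta^{2s})\Big].
\]

\textsc{Step 3.} In $B_{r_0}(z)$, \eqref{taylor} shows that
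\[
E_z=O(S^{p-2}\delta^\alpha)-\sum_{z'\ne z}f(W_{z'}).
\]
The last sum and its gradient are $O(\delta^{\beta+2s})$. Outside this ball,
$|E_z|\le C(\Psi_*+|W_z|^{p-1}S)$.
For $i\ge1$, the function $Z_{zi}$ is odd about $z$, so we may subtract from the last sum its value at $z$. These bounds and Lemma \ref{l:wt} give $\int E_zZ_{zi}=O(\delta^{N+1})$.

The same bounds show that $\delta^{-N}E_zZ_{z0}$ is uniformly integrable, and that its integral over $|x-z|>r$ tends to zero uniformly as $r\to\infty$. After a rigid motion and a dilation by $\ell_T$, the functions $\delta^{-\beta}W$ and $\delta^{-\beta}Z_{z0}$ converge almost everywhere to $\ell_T^{-\beta}\theta_TQ$ and $\beta\ell_T^{-\beta}\theta_TQ_z$. Since $\beta q=N$, we conclude that
\[
\int E_zZ_{z0}=\beta\delta^N\big(|\theta_T|^q\cV_j+o(1)\big).
\]
The lemma follows from \eqref{czi} and $N=\alpha+2s$.
\end{proof}

\subsection{Equations between the Shells}
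The forces between different shells are much smaller than the errors in Lemma \ref{l:red1}. We detect them by an exact identity. Let $\fm_T$ be the part of $\fm$ supported near the centres of $T$, and put
\[
\hat u(x)=\delta^{-\beta}K^{\alpha-2}u(Kx),\qquad\hat\fm_T(x)=\delta^{-\beta}K^{N-2}\fm_T(Kx),\qquad
\mathcal F_T(X)=\int\hat\fm_T\,\cK_X\hat u .
\]
After integration by parts, this definition makes sense for continuous $u$.

\begin{lem}\label{l:red2}
For a consistent triple, $\mathcal F_T(X)=F_T(X)+O(R^{-\alpha-2})+o(1)$, where the constant in the $O$-term is independent of $R$.
\end{lem}
\begin{proof}
In $B_{R/8}$ we have $\hat u=I[\hat\fg]+\hat h$ and $\hat\fg=\hat\ep f(\hat u)+\sum_T\hat\fm_T$, where $\hat\ep=o(1)$ and $\hat h$ is the rescaled $h'$. The function $\hat h$ is $s$-harmonic there and is $O(R^{-\alpha-2})$ everywhere. Its gradient satisfies the same bound near the shells. By \eqref{weak} and interior regularity, $\hat u$ is bounded in $C^1$ on compact subsets of $B_{R/8}$ which avoid the shells.

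Take a smooth cutoff $\psi$ which is $1$ near $T$ and whose support avoids the other shells. Put $\fg_T=\psi\hat\fg=\hat\ep\psi f(\hat u)+\hat\fm_T$. The first two identities in \eqref{conf} give
\[
\mathcal F_T(X)=\int\fg_T\,\cK_X\big(I[\hat\fg-\fg_T]+\hat h\big)+\frac{\kappa\hat\ep}q\int|\hat u|^qX\cdot\nabla\psi .
\]
The last term is $o(1)$. Near the support of $\psi$, the function $\hat\fg-\fg_T$ tends to zero in $C^1$. Thus $I[\hat\fg-\fg_T]-I[\nu-\nu_T]\to0$ in $C^1$ on that support. Since $\fg_T-\nu_T\rightharpoonup0$, the result follows.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm}]
\textsc{Step 1.} We solve the equations
\begin{gather}
\mathcal A_1^T=\mathcal A_2^T=0,\qquad\sum_j\mathcal A_j^T=0,\qquad\mathcal B_1^T=\mathcal B_2^T=0\qquad(T=\mathsf A_\pm,\mathsf B,\mathsf C),\label{sys1}\\
\mathcal F_{\mathsf A_+}(x)=\mathcal F_{\mathsf A_-}(x)=\mathcal F_{\mathsf C}(x)=\mathcal F_{\mathsf C}(\be_1)=0 .\label{sys2}
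\end{gather}
By Lemma \ref{l:red1}, the relation $M(L_*)a^*=0$ and the choice \eqref{Liota},
\begin{align*}
\mathcal A_j^T/a_j^T&=\sum_{j'=1,2}M_{jj'}(L_*)b^T_{j'}+O(\delta^{2s})\qquad(j=1,2),\\
\sum_j\mathcal A_j^T&=\delta^{2s}\cV\,\theta_T^2\big(|\theta_T|^{p-1}-|\theta_T^*|^{p-1}\big)+o(\delta^{2s}).
\end{align*}
For a consistent triple, Lemma \ref{l:red2} and \eqref{mass} show that the vector in \eqref{sys2} equals
\[
D\mathbf F(\bt^*)(\bt-\bt^*)+O(R^{-4})+o(1),
\]
with a constant independent of $R$.

By Propositions \ref{p:lat} and \ref{p:eq}, we can multiply \eqref{sys1}--\eqref{sys2} by a continuous invertible block diagonal matrix to obtain an equivalent system $\mathcal R(\mathbf p,\phi,h)=0$ with the following property. For consistent triples, the components of $\mathcal R-(\mathbf p-\mathbf p^*)$ are $O(\delta^{2s})$ in the variables $b$ and $y$, $o(1)$ in the variables $\theta$, and $O(R^{-4})+o(1)$ in $\bt$. Taking first $R$ large and then $\delta$ small, we get
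\begin{equation}\label{inbox}
\mathbf p-\mathcal R(\mathbf p,\phi,h)\in\mathcal P\quad\text{for every consistent triple}.
\end{equation}

Let $\Pi$ be the nearest point projection onto $\mathcal P$, and consider the map
\[
(\mathbf p,\phi/\Psi,h)\longmapsto\big(\Pi(\mathbf p-\mathcal R),\ \phi'/\Psi,\ h'\big).
\]
It sends the closed convex set defined by $\mathcal P$ and \eqref{set} into itself. For fixed $\delta$, the functions $\phi'$ and $h'$ are uniformly H\"older continuous on $\overline\bB$, so the map is compact. It is continuous by dominated convergence, the uniqueness in Lemma \ref{l:lin}, and Proposition \ref{p:fb}. Schauder's theorem gives a fixed point. This point is consistent, so $\mathcal R=0$ by \eqref{inbox}.

\textsc{Step 2.} We show that $\fm=0$. By \eqref{sys1}, the only multipliers left are the vectors $\mathbf c_z$ at centres of class $0$. Let $z$ be such a centre in $T$. On the support of $Y_{zi}$ we have $u=W_z+O(\delta^\beta)$. Integrating the error term by parts, we find
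\[
\int Y_{zi}\,\cK_Xu=-\lambda_z^{-1}\big(X_i(z)+O(\delta^\alpha)|X(z)|\big)\qquad(i\ge1).
\]
For the fields in \eqref{sys2}, all class $0$ centres of $T$ contribute equally to $\mathcal F_T(X)$. Therefore $\mathcal F_T(X)=0$ implies
\[
|\mathbf c_z\cdot X(z)|\le C\delta^\alpha|\mathbf c_z||X(z)| .
\]
The unit vectors $X(z)/|X(z)|$ form a uniformly nondegenerate basis of the space \eqref{fix}. Hence $\fm_T=0$ for all $T\ne\mathsf B$.

Since $u\in C^{1,s}(\R^N)$, the function $\cK_xu$ vanishes outside $KR\,\Omega$. By \eqref{conf} and \eqref{approx}, $\int\fm\,\cK_xu=0$. This says that $\mathcal F_{\mathsf B}(x)=0$, and the same argument gives $\fm_{\mathsf B}=0$.

After rescaling, $u$ solves \eqref{main} in $\Omega$. It has the sign of $W_z$ at each centre $z$, and both signs occur. Its behaviour at the boundary is given by Proposition \ref{p:fb}.

\textsc{Step 3.} It remains to examine $\Omega$. Put $w(x)=\Upsilon^{-1}u(KRx)$. By \eqref{vclose} and Proposition \ref{p:fb}, $w$ is uniformly close to $w_0>0$ on $\{\frac1{32}\le|x|\le\frac14\}$. It solves $\cL w=\ep f(w)$ there, and $\|w\|_{L^1}\le C(R)$. Interior regularity bounds all its derivatives on $\{\frac1{24}\le|x|\le\frac16\}$, uniformly in $\delta$.

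Consequently, $v$ is the Riesz potential of a sum of two functions. One is bounded in $L^1$ and supported in $B_{1/16}$. The other is $\one_{B_{1/8}}$ times a function bounded in $C^\infty$. Since the indicator is rotation invariant, the functions $v$ form a smoothly bounded family for fixed $R$.

Along a sequence $\delta\to0$, they converge in $\cD$ to a function $v_R$ of the form of the left side of \eqref{multi}. By Proposition \ref{p:fb} and interpolation, the radial functions $\rho$ are smooth and converge to $\rho[v_R,0]$ in $C^\infty$. By \eqref{multi}, the family $v_R$ is smoothly bounded and tends to $v_0$ as $R\to\infty$. Hence $\rho[v_R,0]\to1$ in $C^\infty$. A diagonal choice gives $\rho_k\to1$ in $C^\infty$, and the domains $\Omega_k$ are uniformly convex for large $k$.
\end{proof}

\appendix
\section{The Sign of the Nonlinear Interaction}\label{a:V}

We prove Proposition \ref{p:lat} (4) by showing that
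\begin{equation}\label{Vlim}
\frac{\beta\,\cV}{\kappa|S^{N-1}|}\longrightarrow-2\log4\qquad\text{as }N\to\infty .
\end{equation}
Put
\[
P_0(x,y)=|x+y|^q-|x|^q-|y|^q,\qquad P(x,y)=P_0(x,y)-qxy\big(|x|^{q-2}+|y|^{q-2}\big).
\]

\begin{lem}\label{l:three}
There is an absolute constant $C$ such that, for $2\le q\le3$ and every absolutely summable real sequence $(x_i)$,
\[
\Big|\,\Big|\sum_ix_i\Big|^q-\sum_i|x_i|^q-\sum_{i<j}P_0(x_i,x_j)\Big|\le C\sum_{i<j<l}|x_ix_jx_l|^{q/3}.
\]
\end{lem}
\begin{proof}
Assume that $|x_1|$ is maximal, and put $A=\sum|x_i|$. On $[-A,A]$, a mixed second difference of $|\cdot|^q$ with increments $x,y$ is at most $6A^{q-2}|xy|$ in absolute value. The expression to be estimated equals
\[
\Big[\Big|\sum_ix_i\Big|^q-|x_1|^q-\sum_{j\ge2}\big(|x_1+x_j|^q-|x_1|^q\big)\Big]-\sum_{2\le i<j}P_0(x_i,x_j).
\]
Telescoping the bracket, we bound both parts by $6A^{q-2}\sum_{2\le i<j}|x_ix_j|$. For such a pair, let $A'=\sum_{l\ne i,j}|x_l|$. Then $|x_i|,|x_j|\le A'$ and $A\le3A'$. Hence
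\[
A^{q-2}|x_ix_j|\le3\big(A'|x_ix_j|\big)^{q/3}\le3\sum_{l\neq i,j}|x_ix_jx_l|^{q/3}.\qedhere
\]
\end{proof}

Folding the integrals \eqref{Vj} onto one period cell gives
\[
\frac\cV\kappa=\int_{\R^N/\Lambda}\Big[|Q|^q-\sum_z|Q_z|^q-q\sum_z|Q_z|^{q-2}Q_z(Q-Q_z)\Big].
\]
We apply Lemma \ref{l:three} and unfold again. With sums over pairs and triples modulo $\Lambda$, we obtain
\[
\frac\cV\kappa=\sum_{\{z,z'\}}\int_{\R^N}P(Q_z,Q_{z'})+O\Big(\sum_{\{z,z',z''\}}\int_{\R^N}|Q_zQ_{z'}Q_{z''}|^{q/3}\Big).
\]
Since $\alpha q=2N$, the star-triangle formula (see \cite{GrM}) gives
\[
\int_{\R^N}|Q_zQ_{z'}Q_{z''}|^{q/3}=\pi^{N/2}\frac{\Gamma(N/6)^3}{\Gamma(N/3)^3}\,|e_{zz'}e_{z'z''}e_{z''z}|^{q/6}.
\]
By \eqref{table}, \eqref{long} and Stirling's formula, the sum over triples is $O((3/4)^{N/2})|S^{N-1}|$.

For a pair, send $z'$ to infinity by an inversion and use logarithmic polar coordinates about the image of $z$. This yields
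\[
\int_{\R^N}P(Q_z,Q_{z'})=\frac{2|S^{N-1}|}\beta|e_{zz'}|^{q/2}\int_0^\infty P(e^t,\pm e^{-t})\,dt,
\]
where $\pm$ is the sign of $e_{zz'}$. With $x=e^{-2t}$,
\[
P(e^t,\pm e^{-t})=\mp qe^{-(q-2)t}+e^{qt}\big[(1\pm x)^q-1\mp qx-x^q\big].
\]
The bracket vanishes at $q=2$, and its derivative in $q$ is $O(x^2(1+|\log x|))$. The integral in $t$ is therefore $\mp q/(q-2)+O(q-2)$.

Finally, $\sum_{\{z,z'\}}e_{zz'}=\frac12a^*\cdot M(L_*)a^*=0$. Hence
\[
\frac{\beta\,\cV}{\kappa|S^{N-1}|}=-\frac{2q}{q-2}\sum_{\{z,z'\}}e_{zz'}\big(|e_{zz'}|^{(q-2)/2}-1\big)+o(1)=-2\sum_{\{z,z'\}}e_{zz'}\log|e_{zz'}|+o(1),
\]
where \eqref{long} controls the tails. By \eqref{table}, the last sum tends to $0-\log2+\log2+\log4$. This proves \eqref{Vlim}.

\section{Regularity Estimates for the Free Boundary Problem}\label{a:reg}

\begin{proof}[Proof of Lemma \ref{l:xi}]
Let $\|\phi\|_{\mathcal X}\le1$. The field $\xi_\phi$ is the product of $\psi=\phi/(1-|x|^2)^s$ and a smooth field supported in $\{|x|\ge\frac12\}$. By Section \ref{s:pre}, $\psi$ is bounded in $C^{1+\gamma}(\{\frac13\le|x|\le1\})$, and in $C^{1+\gamma+s}$ on compact subsets of $\{\frac14<|x|<1\}$. It remains to estimate the weighted seminorm at a point $x_0$ with $d=d(x_0)\le\frac14$.

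Let $\ell$ be the affine Taylor polynomial of $\psi$ at $x_0$, and put $\phi_1=\phi-\ell\,(1-|x|^2)_+^s$. Then
\[
|\phi_1(y)|\le C(d+|y-x_0|)^{1+\gamma+s}\quad\text{in }\R^N .
\]
The function $\cL[\ell\,(1-|x|^2)^s_+]$ is affine in $B_1$ by \cite{D}, so $[\cL\phi_1]_{C^\sigma(B_d(x_0))}\le C$. Put $\phi_2=\phi_1\one_{B_d(x_0)}$. Since $\gamma<s$, differentiation of the kernel gives
\[
|\nabla\cL(\phi_1-\phi_2)|\le Cd^{\gamma-s}\quad\text{in }B_{3d/4}(x_0).
\]
Thus $[\cL\phi_2]_{C^\sigma}\le C$ in this ball. Testing with a bump function shows that a weighted mean of $\cL\phi_2$ is $O(d^\sigma)$, and so $|\cL\phi_2|\le Cd^\sigma$ there. By the interior estimate, $d^{-1-\gamma-s}\phi_1(x_0+d\,\cdot)$ is bounded in $C^{1+\gamma+s}(B_{1/2})$. Dividing by $(1-|x|^2)^s$, we obtain
$[\nabla\psi]_{C^{\gamma+s}(B_{d/2}(x_0))}\le Cd^{-s}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:hol}]
Let $\mathbf k(z)=z\,(z\cdot z)^{-(N+2s)/2}$. Choose a smooth radial function $\chi$, supported in $\{\frac12\le|z|\le1\}$, with $\int_0^\infty\chi(z/r)\,dr/r=1$ for $z\neq0$. Define
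\[
J_r(x)=\int\chi\Big(\frac{x-y}r\Big)\,\mathbf k(\Phi(x)-\Phi(y))\cdot\operatorname{cof}D\Phi(y)\nabla a(y)\,dy .
\]
Integrating by parts in the definition of $(-\Delta)^s$, as in \cite[Section 2]{AR}, and changing variables, we get
\[
[\cL(a\circ\Phi^{-1})](\Phi(x))=c\int_0^\infty J_r(x)\,\frac{dr}r=:\mathcal T(x).
\]
The function $J_r$ is defined and holomorphic in $(\xi,b)$ also for complex $b$ and small complex $\xi$. It suffices to prove a locally uniform bound for $\mathcal T$ in $C^\sigma(\overline{B_1})$ for these complex data. Cauchy's formula then gives analyticity with values in that space.

\textsc{Step 1.} Suppose that $(\Phi,a)$ is bounded in $C^{1+\gamma+s}(B_{2r}(x))$ and that $D\Phi$ is close to the identity. Then
\begin{equation}\label{Jr}
|J_r(x)|+r|\nabla J_r(x)|\le Cr^\sigma .
\end{equation}
Indeed, if $\Phi$ and $a$ are replaced by their affine Taylor polynomials at $x$, then $J_r$ vanishes identically because $\mathbf k$ is odd. The replacement changes the integrands of $J_r(x)$ and $r\nabla J_r(x)$ by $O(r^{1-N-2s}r^{\gamma+s})$.

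Estimate \eqref{Jr} and the inequality
\begin{equation}\label{dy}
\int_0^\infty\min\{r^\sigma,\,|x-x'|r^{\sigma-1}\}\,\frac{dr}r\le C|x-x'|^\sigma
\end{equation}
give the required bound on compact subsets of $B_1$. Here the scales $r\geq c>0$ cause no difficulty, as $J_r=0$ for $r>4$.

\textsc{Step 2.} Let $d=d(x_0)<\frac18$. We compare $(\Phi,a)$ with the flat model
\[
\Phi^0(y)=\Phi(x_0)+D\Phi(x_0)(y-x_0),\qquad a^0(y)=c_1\Big(1-\frac{y\cdot x_0}{|x_0|}\Big)_+^{1+s},
\]
where $c_1$ is the boundary value of $w_0/(1-|x|)^{1+s}$. Let $J_r^0$ be the corresponding integral over $\R^N$. For $x,x'\in B_{d/8}(x_0)$,
\begin{equation}\label{flat}
\int_0^\infty\big(J_r^0(x)-J_r^0(x')\big)\frac{dr}r=0 .
\end{equation}
The integral converges by \eqref{Jr} and the bound $|\nabla J^0_r|\le Cr^{-s}$ for $r\ge d/8$. For real $D\Phi(x_0)$, the identity holds because each first derivative of $a^0\circ(\Phi^0)^{-1}$ is a multiple of $\ell_+^s$ with $\ell$ affine, and $\ell_+^s$ is $s$-harmonic in $\{\ell>0\}$. The complex case follows by analytic continuation.

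Let $x\in B_{d/8}(x_0)$ and $r\ge d/8$. In $B_{2r}(x_0)$ we have $|\nabla a|+|\nabla a^0|\le Cr^s$, and $|D\Phi-D\Phi^0|\le Cr^\gamma$ wherever $\Phi$ is defined. The mean of $|\nabla a-\nabla a^0|$ over this ball is at most $Cr^{s+\gamma}$. For $r\geq\frac1{16}$ this is clear. For smaller $r$ the mean is even $O(r^{1+s})$, because the two distance functions differ by $O(r^2)$ and $t_+^s$ has a locally integrable derivative. Hence
\[
|\nabla(J_r-J_r^0)(x)|\le Cr^{-2s}r^{s+\gamma}=Cr^{\sigma-1}.
\]

For $r\le d/8$, rescale $B_{d/2}(x_0)$ to $B_{1/2}$, dividing $\Phi-\Phi(x_0)$ by $d$ and $a$ by $d^{1+s}$. The rescaled pair and the rescaled model differ by $O(d^\gamma)$ in $C^{1+\gamma+s}$. The bound \eqref{Jr} holds in a fixed complex neighbourhood of these pairs. By Cauchy's estimate, it holds for their difference with an extra factor $Cd^\gamma$. Scaling back, we find
\[
|(J_r-J_r^0)(x)|+r|\nabla(J_r-J^0_r)(x)|\le Cd^{1-s}d^\gamma(r/d)^\sigma=Cr^\sigma .
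\]
Together with \eqref{dy} and \eqref{flat}, these estimates give $[\mathcal T]_{C^\sigma(B_{d/8}(x_0))}\le C$, independently of $x_0$. Summing along chains of balls with geometrically decreasing radii gives the bound in $C^\sigma(\overline{B_1})$.
\end{proof}

\end{document}
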